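\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\dv}{div}
\def\Aut{\mathbf{Aut}}
\def\SL{\mathbf{SL}}
\def\Gm{\mathbf{G}_m}
\def\fg{\mathfrak g}
\def\Z{\mathbb Z}
\def\e{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}

\title{Finiteness of twisted forms of classical groups and simple Lie superalgebras over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a smooth curve over a field of characteristic zero that has finitely many extensions of each degree. We show that the torsors over $C$ under any classical group fall into finitely many classes over the function field. This proves the conjecture of Chernousov, Rapinchuk and Rapinchuk on good reduction over curves for classical groups, together with the properness of their global-to-local maps. It also gives a finiteness theorem for the twisted forms over $C$ of every finite dimensional simple Lie superalgebra with nonzero odd part.
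\end{abstract}

2020 MSC: Primary 11E72. Secondary 11E39, 17B67, 20G15.

\section{Introduction}

A twisted loop algebra based on a finite dimensional simple Lie superalgebra $\fg$ determines a torsor under $\Aut\,\fg$ over the punctured affine line. Grantcharov and Pianzola \cite{GP} computed $\Aut\,\fg$. They showed that, over an algebraically closed field of characteristic zero, these torsors correspond to the conjugacy classes of its finite group of components. They compare this finiteness with a theorem of Borel and Serre \cite{BS}: if a field $k$ of characteristic zero is {\it of type} (F), that is, has finitely many extensions of each degree, then $H^1(k,G)$ is finite for every linear algebraic group $G$. Their proof uses particular features of the ring $k[t^{\pm1}]$. One would like a Borel--Serre theorem for every curve over every field of type (F).

Torsors on a general curve have moduli, so they must be counted up to isomorphism over the function field $K$. In this form the question is a conjecture of Chernousov, A.~Rapinchuk and I.~Rapinchuk (\cite{CRR}, Conjecture 6.3; see also \cite{RR}): {\it an absolutely almost simple $K$-group has only finitely many forms with good reduction at all points of the curve.} For the affine line and the punctured affine line it follows from \cite{RaR} and \cite{CGP}. For arbitrary curves it is known for inner forms of type $A$ \cite{R1}, and for spinor groups of quadratic forms, certain unitary groups and groups of type $G_2$ \cite{CRR}. Quaternionic skew-hermitian forms are studied in \cite{Sr}, and \cite{R2} is a recent survey. The related finiteness of Tate--Shafarevich sets is known for tori \cite{RR}; see \cite{RRo} for groups of multiplicative type. These results rest on classifying the objects by commutative cohomology. No such classification is known for hermitian forms over division algebras of large index, or for reduced norms.

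We prove both finiteness statements for all classical groups, of any isogeny type, over all fields of type (F) and characteristic zero. Only classical groups and $G_2$ occur in the automorphism groups found in \cite{GP}, so this settles the question for simple Lie superalgebras with nonzero odd part. The conjecture remains open for trialitarian $D_4$ and for $F_4,E_6,E_7,E_8$, apart from the isotropic forms covered by Theorem \ref{good}. Our proof gives no explicit bound.

The idea is to aim first for {\it countability}, which needs no control of degrees or ranks. There are three ingredients:

\medskip
(a) A partition of the closed points of the curve into countably many classes, within which residues can be moved from one point to another.

(b) The countability of the set of torsors, up to isomorphism over $K$.

(c) The passage from countable to finite.
\medskip

We establish (a) in \S\ref{gen}. It combines descent in the manner of Chevalley and Weil with the divisibility argument behind Suslin's rigidity theorem \cite{Su}.

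For adjoint groups, (b) is proved in \S\ref{herm}. We lower the index of a division algebra by odd degree and quadratic extensions, as Bayer-Fluckiger and Parimala do in \cite{BP}, and use (a) to absorb the ramification this creates. In \S\ref{center} we pass from adjoint to reductive groups by means of (a) and the norm principle of Gille and Merkurjev.

Step (c) is carried out in \S\ref{proofs}. Anisotropic torsors have equations of bounded degree, as in Harder's reduction theory \cite{H2}. By the usual compactness argument of model theory, infinitely many of them would produce uncountably many over an ultrapower of $k$. That ultrapower is again of type (F), and this contradicts (b).

\section{Conventions and notation}

{\it Throughout, $k$ is a field of characteristic zero and of type} (F). Examples are the fields $k_0((s_1))\cdots((s_r))$ with $k_0$ algebraically closed, real closed or $p$-adic, and all fields of characteristic zero with finitely generated absolute Galois group. Finite sets count as countable.

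A {\it curve} is a smooth connected affine curve $C=\Spec R$ over $k$, not necessarily geometrically connected. Its function field is $K$. For a closed point $x$ we write $k(x)$ for the residue field, $O_x$ for the completed local ring and $K_x$ for its fraction field. A {\it $C$-group} is a smooth affine group scheme $G$ over $C$, and ${}^EG$ is its twist by a torsor $E$. Put
$$
\Xi(C,G)=\mbox{Image}\big(H^1_{\acute et}(C,G)\to H^1(K,G)\big).
$$
To {\it shrink} $C$ is to replace it by a dense open subset. This can only enlarge $\Xi(C,G)$. In bounding this set we may therefore assume that any given subgroup, quotient or isomorphism over $K$ is defined over $C$.

The adjoint semisimple quotient of a connected linear $K$-group is a product of Weil restrictions of absolutely simple groups. We call the group {\it quasi-classical} if each of these has type $A,B,C,D$ or $G_2$ and none is a trialitarian $D_4$. The property is preserved by inner twists, field extensions, Weil restrictions, quotients and passage to parabolic subgroups. A disconnected $K$-group $G$ is quasi-classical if $({}^EG)^0$ is so for every $G$-torsor $E$ over $K$.

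\section{Twisted current algebras}

Let $\fg$ be a finite dimensional Lie superalgebra over $k$. A {\it twisted current algebra} of type $\fg$ on $C$ is an $R$-Lie superalgebra that becomes isomorphic to $\fg\otimes_kR$ over an \'etale covering of $C$. These algebras are classified by $H^1_{\acute et}(C,\Aut\,\fg)$. For $k$ algebraically closed, $\fg$ simple and $R=k[t^{\pm1}]$, they are the twisted loop algebras \cite{GP}. We say that two of them are in the same {\it genus} if they are isomorphic locally for the Zariski topology.

A genus may be infinite. Take $\fg=\mathfrak{sl}(m|n)=\fg_{-1}\oplus\fg_0\oplus\fg_1$ with $m\ne n$, and an invertible $R$-module $L$. Then
$$
(\fg_{-1}\otimes L^{-1})\oplus(\fg_0\otimes R)\oplus(\fg_1\otimes L)
$$
is in the genus of $\fg\otimes R$, and it determines $L^{\otimes mn}$ up to inversion. On an affine complex elliptic curve this gives infinitely many $R$-isomorphism classes. So it is the genera that should be counted.

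\section{Statements of the main theorems}

\begin{theorem}\label{main}
If $G$ is a $C$-group and $G_K$ is quasi-classical, then $\Xi(C,G)$ is finite.
\end{theorem}

A semisimple $K$-group has {\it good reduction} at $x$ if over $K_x$ it is the generic fiber of a semisimple $O_x$-group scheme.

\begin{theorem}\label{good}
Let $G$ be a semisimple $K$-group. Up to isomorphism, only finitely many $K$-forms of $G$ have good reduction at every closed point of $C$ and have quasi-classical semisimple anisotropic kernel.
\end{theorem}

Thus the conjecture holds for the types $A_n$, $B_n$, $C_n$, $D_n$ $(n\neq4)$ and $G_2$, and for the non-trialitarian forms of $D_4$. The theorem also covers all isotropic forms of types $D_4$, $F_4$ and $E_6$.

\begin{theorem}\label{proper}
For every quasi-classical linear $K$-group $G$, the map $H^1(K,G)\to\prod_{x\in C}H^1(K_x,G)$ has finite fibers.
\end{theorem}

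For example, let $A$ be a central simple $K$-algebra of any index. Then the reduced norms of $A$ have finite index in the group of elements of $K^\times$ that are reduced norms over every $K_x$.

\begin{theorem}\label{super}
Let $\fg$ be a finite dimensional Lie superalgebra over $k$ such that $\fg\otimes\bar k$ is simple and $\fg_{\bar1}\ne0$. The twisted current algebras of type $\fg$ on $C$ form finitely many genera.
\end{theorem}

\section{Generalities about curves and torsors}\label{gen}

We shall use four known facts.

\medskip
(F1) The fields $k(x)$ and $K_x$ are of type (F). Hence $H^1(k(x),G)$ and $H^1(K_x,G)$ are finite for every linear algebraic group $G$ over these fields \cite{BS}.

(F2) The groups $H^i(k,M)$ are finite for every finite Galois module $M$ \cite{R1}. By the Hochschild--Serre spectral sequence, $H^i_{\acute et}(C,\mu)$ is finite for every commutative finite \'etale $C$-group $\mu$. In particular $\Pic(C)/n$ is finite. The set $H^1_{\acute et}(C,\Gamma)$ is finite for every finite \'etale $C$-group $\Gamma$, because $\pi_1(C)$ is an extension of a group of type (F) by a topologically finitely generated group.

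(F3) A class of $H^1(K,G)$ that comes from $H^1(O_x,G)$ for all $x$ lies in $\Xi(C,G)$. One spreads the torsor over an open set and glues at the remaining points (cf.\ \cite{H1}).

(F4) Over a discrete valuation ring containing $k$, a generically trivial torsor under a reductive group scheme is trivial \cite{N}.

\begin{lemma}\label{mult}
If $Z$ is a $C$-group of multiplicative type, then $\Xi(C,Z)$ is finite.
\end{lemma}

\begin{proof}
The group $H^1(K,Z^0)$ is killed by some $n\geq 1$, and $H^1(C,Z^0)/n$ embeds in the finite group $H^2(C,Z^0[n])$. Moreover $H^1(C,Z/Z^0)$ is finite.
\end{proof}

The next lemma is a form of a theorem of Chernousov, Gille and Reichstein \cite{CGR}.

\begin{lemma}\label{finite}
Let $H$ be a linear $k$-group with $H^0$ reductive. Every $H$-torsor over $K$ admits a reduction to a finite $k$-subgroup of $H$.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $H$, with normalizer $N$, and put $\Gamma=N/T$. The twisted group has a maximal torus, so the torsor reduces to $N$. There is a finite $k$-subgroup $S_0$ with $N=TS_0$ \cite{Br}. Then $N/(T\cap S_0)=T'\rtimes\Gamma$ with $T'$ a torus. A torsor under this group is given by a $\Gamma$-torsor $a$ and a class in $H^1(K,{}^aT')$. The class is killed by some $d\geq 1$, so it comes from ${}^aT'[d]$. The original torsor therefore reduces to the inverse image of $T'[d]\rtimes\Gamma$ in $N$.
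\end{proof}

\begin{proposition}\label{move}
Let $H$ be as above, let $E$ be an $H$-torsor over $C$, and let $n\ge1$. After shrinking $C$, its closed points can be divided into countably many classes with the following property. For $x,x'$ in the same class there are a finite extension $k'/k$, a connected finite \'etale cover $C'\to C_{k'}$ with function field $K'$, points $y,y'\in C'(k')$ and $f\in K'^\times$ such that:

(i) $E_{C'}$ is the pullback of an $H$-torsor over $k'$;

(ii) $y$ and $y'$ lie over $x$ and $x'$, with $K'_y=K_x$ and $K'_{y'}=K_{x'}$;

(iii) $\dv f\equiv y-y'\pmod n$.
\end{proposition}

\begin{proof}
By Lemma \ref{finite} we may assume that $E$ is induced from a torsor $Q$ over $C$ under a finite $k$-subgroup $S$. Given $x$, identify $k(x)$ with a subfield $k'$ of $\bar k$. The fiber $Q_x$ is isomorphic to a member $Q'$ of a fixed set of representatives of the finite set $H^1(k',S)$. The finite \'etale cover ${\rm Isom}_S(Q_{k'},Q')$ of $C_{k'}$ then has a $k'$-point $y$ over $x$. Let $C'$ be the component containing $y$. Over $C'$ the torsor $Q$ is the pullback of $Q'$.

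Attach to $x$ the data $k'$, $Q'$, $C'$ and the class of $y$ in $\Pic(C')/n$. There are countably many possibilities for $k'$, and for each of them finitely many for the rest. Two points with the same data have the required property.
\end{proof}

\section{Hermitian forms}\label{herm}

\subsection{Residues}

In this section an {\it algebra} is a separable $R$-algebra $A$, finite and projective as an $R$-module, with an $R$-linear involution $\sigma$. After shrinking $C$, it is the twist of a constant algebra by a torsor under the automorphism group of the latter. That group has reductive identity component, so Proposition \ref{move} applies.

Let $\e=\pm1$. If a field $F$ is an $R$-algebra, $W^\e(A_F)$ denotes the Witt group of nondegenerate $\e$-hermitian forms over $A_F$. Every class contains an anisotropic form, meaning one with no nonzero totally isotropic submodule. A form has class zero if and only if it has a Lagrangian, that is, a submodule equal to its own orthogonal.

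Let $\pi$ be a uniformizer at $x$. By Hensel's lemma $A\otimes O_x\simeq A_{k(x)}[[\pi]]$ as algebras with involution. Springer's theorem (\cite{La} in the hermitian case) gives
$$
W^\e(A_{K_x})=W^\e(A_{k(x)})\oplus\pi W^\e(A_{k(x)}).
$$
The first summand consists of the classes of unimodular forms over $A\otimes O_x$, which we call {\it unramified}. Let $W_x^\e(A)$ be the quotient by this summand. It is isomorphic to $W^\e(A_{k(x)})$. It is countable, since by (F1) each module over $A_{k(x)}$ carries finitely many isometry classes of forms. We denote by ${\cal K}^\e(A)$ and ${\cal C}^\e(A)$ the kernel and cokernel of the residue map
$$
\partial:W^\e(A_K)\to\bigoplus_xW_x^\e(A).
$$
Shrinking $C$ enlarges ${\cal K}^\e(A)$ and replaces ${\cal C}^\e(A)$ by a quotient.

\begin{proposition}\label{coker}
After shrinking $C$, the group ${\cal C}^\e(A)$ is countable.
\end{proposition}

\begin{proof}
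Apply Proposition \ref{move} with $n=2$. It suffices to show that, for $x\ne x'$ in the same class, $W^\e_x(A)$ and $W^\e_{x'}(A)$ have the same image in ${\cal C}^\e(A)$.

Over $C'$ our algebra is the pullback of a $k'$-algebra $A'$. For $h\in W^\e(A')$ the class $fh\in W^\e(A_{K'})$ is unramified away from $y$ and $y'$, because $f$ has even valuation there. Consider $\Tr_{K'/K}(fh)\in W^\e(A_K)$. Over each completion of $K$ it is the sum of the local traces, and traces along \'etale extensions preserve unimodular forms. By (ii), its only residues are the class of $fh$ in $W^\e_x(A)$ and the class of $fh$ in $W^\e_{x'}(A)$. Since $f$ has odd valuation at $y$ and $y'$, each of these runs through the whole group as $h$ varies.
\end{proof}

\subsection{Quadratic extensions}

Let $d\in R^\times$, and let $\iota$ be the conjugation of $R[\sqrt d]=R[X]/(X^2-d)$. Write $B_+$ and $B_-$ for $B=A\otimes_R R[\sqrt d]$ with the involutions $\sigma\otimes1$ and $\sigma\otimes\iota$ respectively. For any field $F$ over $R$ we have maps
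\begin{equation}\label{seq}
W^{-\e}(A_F)\stackrel{\alpha}{\to}W^\e(B_{-,F})\stackrel{\beta}{\to}W^\e(A_F)\stackrel{\gamma}{\to}W^\e(B_{+,F}).
\end{equation}
Here $\gamma$ is extension of scalars, and $\alpha$ is extension of scalars followed by multiplication by $\sqrt d$. Writing a form over $B_-$ as $b=b_0+\sqrt d\,b_1$ with $b_0,b_1$ valued in $A$, we put $\beta(b)=b_0$. This is part of a well known exact sequence (\cite{Le}, \cite{GM}). We prove what we need.

\begin{lemma}\label{exact}
We have $\ker\beta={\rm im}\,\alpha$ and $\ker\gamma\subset{\rm im}\,\beta$.
\end{lemma}

\begin{proof}
For a form $(V,h)$ over $A_F$, the submodule $V\otimes1$ is a Lagrangian of $\beta\alpha(h)$. Conversely, let $(V,b)$ be anisotropic over $B_{-,F}$, and let $L$ be a Lagrangian of $b_0$. Then $L\cap L\sqrt d$ is a $B_F$-submodule on which $b_0$, and hence $b$, vanishes. So it is zero, and $V=L\oplus L\sqrt d$ by dimension. On $L$ we have $b=\sqrt d\,b_1$ with $b_1$ a $(-\e)$-hermitian form. Thus $b=\alpha(b_1|_L)$.

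Now let $(V,h)$ be anisotropic over $A_F$, and let $L$ be a Lagrangian of $\gamma(h)$. The submodule $L\cap\iota L$ descends to a totally isotropic submodule of $V$, so $V\otimes_AB=L\oplus\iota L$. Let $J$ act as $\sqrt d$ on $L$ and as $-\sqrt d$ on $\iota L$. It commutes with $\iota$, so it descends to a skew-adjoint endomorphism of $V$ with $J^2=d$. Make $V$ a $B_F$-module through $J$. Then
$$
b(u,v)=h(u,v)+d^{-1}\sqrt d\;h(u,Jv)
$$
is an $\e$-hermitian form over $B_{-,F}$, and $\beta(b)=h$.
\end{proof}

The three maps preserve unimodular forms and commute with multiplication by $\pi$. They therefore commute with $\partial$, and the maps induced on the groups $W_x$ are those of (\ref{seq}) for $F=k(x)$.

\subsection{Unramified forms}

\begin{proposition}\label{kernel}
The group ${\cal K}^\e(A)$ is countable for every algebra $A$ on every curve.
\end{proposition}

\begin{proof}
We use induction on $m(A)$, the largest power of $2$ dividing the index of a simple factor of $A_K$. The symmetric central elements of $A$ form a finite \'etale $R$-algebra. Replacing $C$ by the components of its spectrum, we may assume that this algebra is $R$. If the center of $A_K$ is $K\times K$, the Witt group is zero. So we assume that $A_K$ is simple.

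Restriction to an extension of $K$ of odd degree is injective on Witt groups (\cite{BL}, Proposition 1.2). It preserves unramified classes and does not change $m(A)$. We may therefore make such extensions freely. Let $K_2$ be the fixed field of a Sylow $2$-subgroup of the absolute Galois group of $K$. Over $K_2$ our algebra is Brauer equivalent to a division algebra $D$ of degree $m(A)$, with an involution of the same kind.

\smallskip
{\it The case $m(A)=1$.} We may assume that $A_K$ is split. After shrinking $C$, Morita equivalence reduces us to alternating forms, quadratic forms, or hermitian forms over a quadratic extension. The first have trivial Witt group, and the last embed in quadratic forms by the trace.

For quadratic forms we argue as in \cite{CRR}. Let $I$ be the fundamental ideal of $W(K)$ and let ${\cal K}$ be the unramified subgroup. By Milnor's conjecture \cite{OVV}, the quotient $({\cal K}\cap I^n)/({\cal K}\cap I^{n+1})$ embeds in the unramified part of $H^n(K,\Z/2)$. This is the image of $H^n_{\acute et}(C,\Z/2)$, which is finite by (F2). Hence ${\cal K}$ has finite image in every $W(K)/I^n$. By the Arason--Pfister theorem, two forms of dimension less than $2^{n-1}$ that are congruent modulo $I^n$ have the same Witt class. So ${\cal K}$ is a countable union of finite sets.

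\smallskip
{\it The case $m(A)>1$.} Choose $a\in D\setminus K_2$, symmetric if the involution is of the second kind. The field $K_2(a)$ contains a quadratic extension $K_2(\sqrt d)$ of $K_2$. Together with the center of $D$ it generates a subfield of $D$ that is quadratic over the center, so adjoining $\sqrt d$ lowers the index. After an extension of odd degree and a shrinking, we thus have $d\in R^\times$ with $m(B_\pm)<m(A)$. By induction and Proposition \ref{coker}, we may assume that ${\cal K}^\e(B_+)$, ${\cal K}^\e(B_-)$ and ${\cal C}^{-\e}(A)$ are countable.

Since $\gamma$ maps ${\cal K}^\e(A)$ into ${\cal K}^\e(B_+)$, it remains to bound $N={\cal K}^\e(A)\cap\ker\gamma$. For $h\in N$ choose $b(h)\in W^\e(B_{-,K})$ with $\beta b(h)=h$. Then $\beta\partial b(h)=\partial h=0$. By Lemma \ref{exact} over the residue fields, we can choose
$$
c(h)\in\bigoplus_xW_x^{-\e}(A)\quad\mbox{with}\quad\partial b(h)=\alpha c(h).
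$$
Suppose that $c(h)$ and $c(h')$ have the same image in ${\cal C}^{-\e}(A)$, say $c(h)-c(h')=\partial w$. Then $b(h)-b(h')-\alpha w$ lies in ${\cal K}^\e(B_-)$, and $\beta$ maps it to $h-h'$. Thus $N$ is covered by countably many cosets of the countable group $\beta{\cal K}^\e(B_-)$.
\end{proof}

\subsection{Adjoint groups}

\begin{proposition}\label{adjoint}
If $G$ is an adjoint semisimple $C$-group and $G_K$ is quasi-classical, then $\Xi(C,G)$ is countable.
\end{proposition}

\begin{proof}
By Shapiro's lemma we may assume that $G_K$ is absolutely simple. In type $G_2$ the torsors correspond to octonion algebras. These are determined over $K$ by their norm forms, and Proposition \ref{kernel} applies.

In the other types, after shrinking $C$, we have $G=(U/Z)^0$ (\cite{KMRT}, \S26). Here $U$ is the isometry group of an algebra $(A,\sigma)$, and $Z$ is the group of unitary elements of the center of $A$. The map $H^1(K,G)\to H^1(K,U/Z)$ has finite fibers, so it suffices to treat $U/Z$.

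The boundary map $H^1(C,U/Z)\to H^2(C,Z)$ has finite image by (F2). Indeed $Z=\mu_2$ for involutions of the first kind, and for the second kind the map factors through $H^2(C,\mu)$, where $\mu$ is the center of the special unitary group. Choose a torsor $E$ in each nonempty fiber. After twisting by $E$, that fiber is the image of $H^1(C,{}^EU)$, which classifies unimodular hermitian forms of rank one over ${}^EA$. By Witt cancellation $\Xi(C,{}^EU)$ embeds in ${\cal K}^{+1}({}^EA)$, so it is countable.
\end{proof}

\section{The contribution of the center}\label{center}

No restriction on the type is needed in this section. Let $G$ be a reductive $C$-group with center $Z$, and put $\bar G=G/Z$. Let $\mu$ be the kernel of the simply connected cover of $\bar G$, and let $n$ be its exponent. For every field $F$ over $R$ we have a boundary homomorphism $\delta:\bar G(F)\to H^1(F,\mu)$. Composing with the natural map $\mu\to Z$ gives the boundary homomorphism $\delta_Z:\bar G(F)\to H^1(F,Z)$.

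We need the norm principle of Gille and Merkurjev (\cite{G}, Th\'eor\`eme II.3.2; \cite{M}). It states that if $K'/K$ is finite and $g\in\bar G(K')$ is R-equivalent to $1$, then
\begin{equation}\label{norm}
\cor_{K'/K}\delta(g)\in\delta\bar G(K).
\end{equation}
This applies to $g=\lambda(f)$ for any cocharacter $\lambda$ of $\bar G_{K'}$ and any $f\in K'^\times$.

For $D=\mu$ or $D=Z$, let $D_x$ be the quotient of $H^1(K_x,D)$ by the image of $H^1(O_x,D)$. Let $\partial:H^1(K,D)\to\bigoplus_xD_x$ be the natural map. Denote by $\Lambda_x$ the image of $\delta\bar G(K_x)$ in $\mu_x$. It is finite by (F1).

\begin{lemma}\label{cycles}
After shrinking $C$, the group ${\cal C}=\big(\bigoplus_x\Lambda_x\big)/\partial\delta\bar G(K)$ is countable.
\end{lemma}

\begin{proof}
Apply Proposition \ref{move} to the torsor that presents $\bar G$ as a twist of a split group. Let $x\ne x'$ be in the same class. Over $C'$ the group $\bar G$ is the pullback of a $k'$-group $G'$.

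Write $K_x=K'_y=k'((\pi))$. By the Cartan decomposition (see \cite{AHH}), $G'(k'((\pi)))$ is generated by $G'(k'[[\pi]])$ and the elements $\lambda(\pi)$, where $\lambda$ runs over the $k'$-cocharacters of $G'$. Hence $\Lambda_x$ is generated by the classes $[\lambda]_x$ of $\delta\lambda(\pi)$. Likewise $\Lambda_{x'}$ is generated by the classes $[\lambda]_{x'}$.

By (iii), the class $\delta\lambda(f)\in H^1(K',\mu)$ has residue $[\lambda]_x$ at $y$, residue $-[\lambda]_{x'}$ at $y'$, and no other residue. Corestriction along \'etale extensions preserves unramified classes, so (ii) gives
$$
\partial\cor_{K'/K}\delta\lambda(f)=[\lambda]_x-[\lambda]_{x'}.
$$
By (\ref{norm}) this vanishes in ${\cal C}$. Thus the finite groups $\Lambda_x$ and $\Lambda_{x'}$ have the same image in ${\cal C}$.
\end{proof}

\begin{proposition}\label{fibers}
The fibers of $\Xi(C,G)\to\Xi(C,\bar G)$ are countable.
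\end{proposition}

\begin{proof}
By twisting, it suffices to consider the fiber over the trivial class. Shrink $C$ as in Lemma \ref{cycles}. Let $\Theta$ be the group of all $\xi\in H^1(K,Z)$ such that $\partial\xi$ lies in the image of $\bigoplus\Lambda_x$. It contains $\delta_Z\bar G(K)$. The kernel of $\partial$ is finite by (F3) and Lemma \ref{mult}. Hence $\Theta/\delta_Z\bar G(K)$ is countable.

Let $E$ be a $G$-torsor over $C$ such that $E/Z$ is generically trivial. Then $E_K$ comes from some $\xi\in H^1(K,Z)$. By (F4), $E/Z$ is trivial over each $O_x$, so $E_{O_x}$ comes from some $\xi_x\in H^1(O_x,Z)$. Over any field $F$, the fibers of $H^1(F,Z)\to H^1(F,G)$ are the cosets of $\delta_Z\bar G(F)$. Taking $F=K_x$ gives $\xi-\xi_x\in\delta_Z\bar G(K_x)$, so $\xi\in\Theta$. Taking $F=K$ shows that $E_K$ depends only on the class of $\xi$ in $\Theta/\delta_Z\bar G(K)$.
\end{proof}

Propositions \ref{adjoint} and \ref{fibers} together give the following.

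\begin{proposition}\label{countable}
If $G$ is a reductive $C$-group and $G_K$ is quasi-classical, then $\Xi(C,G)$ is countable.
\end{proposition}

\section{The proofs of Theorems \ref{main}, \ref{good}, \ref{proper} and \ref{super}}\label{proofs}

\subsection{Anisotropic torsors}

Let $R=k[t,1/p]$ for a nonzero polynomial $p$, and let $G$ be a reductive $C$-group. Embed $G_K$ in some $\SL_n$. The quotient is affine, so it is a closed orbit in ${\mathbb V}\otimes K$ for some representation ${\mathbb V}$ of $\SL_n$ over $k$. After shrinking $C$, we have $G\subset\SL_{n,R}$, and $Y=\SL_{n,R}/G$ is a closed subscheme of ${\mathbb V}\otimes R$.

Since $H^1(R,\SL_n)$ is trivial, every $G$-torsor $E$ over $C$ is the fiber of $\SL_n\to Y$ over some $\tau\in Y(R)$. The stabilizer of $\tau$ is ${}^EG$. Two points give isomorphic torsors over a field $F\supset R$ if and only if they lie in the same $\SL_n(F)$-orbit. Fix a basis of ${\mathbb V}$ consisting of weight vectors for the diagonal torus, with weights $\chi_j$. Write $\tau_j$ for the coordinates of $\tau$.

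\begin{lemma}\label{hull}
If the stabilizer of $\tau\in Y(K)$ is $K$-anisotropic, then $0$ lies in the interior of the convex hull of $\{\chi_j:\tau_j\neq0\}$.
\end{lemma}

\begin{proof}
Otherwise there is a nontrivial diagonal cocharacter $\lambda$ with $\langle\chi_j,\lambda\rangle\ge0$ whenever $\tau_j\ne0$. Then $\tau'=\lim_{s\to0}\lambda(s)\tau$ exists. It is fixed by $\lambda$, and it lies in $Y(K)$ because $Y$ is closed.

Let $U$ be the unipotent radical of the parabolic subgroup attached to $\lambda$. Over $\bar K$, a limit that stays in the orbit is $U$-conjugate to the original point (\cite{BMRT}, Theorem 3.3). So the transporter from $\tau'$ to $\tau$ in $U$ is a torsor under a unipotent $K$-group, and it has a $K$-point $u$. Then $u\lambda u^{-1}$ fixes $\tau$, a contradiction.
\end{proof}

\begin{lemma}\label{bounded}
There are integers $N,N'$ with the following property. Every torsor $E$ over $C$ with ${}^EG_K$ anisotropic is given by a point $\tau\in Y(R)$ for which all $p^N\tau_j$ are polynomials of degree at most $N'$.
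\end{lemma}

\begin{proof}
Let $\tau\in Y(R)$ give $E$, and let $x$ be one of the finitely many points of ${\mathbb P}^1\setminus C$. By (F1), $\SL_n(K_x)$ has finitely many orbits on $Y(K_x)$. Choose $g_x\in\SL_n(K_x)$ such that $g_x\tau$ belongs to a fixed finite set.

The lattices $g_x^{-1}O_x^n$ extend $R^n$ to a vector bundle on ${\mathbb P}^1$ with trivial determinant, and this bundle is a sum of line bundles. So there are $g\in\SL_n(R)$ and a diagonal cocharacter $\nu$ such that
$$
g_x\in\SL_n(O_x)\,g\quad(x\ne\infty),\qquad g_\infty\in\SL_n(O_\infty)\,\nu(t)\,g.
$$
Replace $\tau$ by $g\tau$. Then $\tau$ has poles of bounded order at the finite points, and $\nu(t)\tau$ has a pole of bounded order at infinity. Thus, for $N,N_1$ independent of $E$, we have $p^N\tau_j\in k[t]$ and
$$
\deg(p^N\tau_j)+\langle\chi_j,\nu\rangle\le N_1\quad\mbox{whenever }\tau_j\ne0.
$$
In particular $\langle\chi_j,\nu\rangle\le N_1$ for these $j$. By Lemma \ref{hull} this confines $\nu$ to one of finitely many bounded polyhedra. The same inequality then bounds the degrees.
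\end{proof}

\begin{proposition}\label{aniso}
If $G_K$ is quasi-classical, the torsors $E$ with ${}^EG_K$ anisotropic give only finitely many elements of $\Xi(C,G)$.
\end{proposition}

\begin{proof}
Suppose not. Choose points $\tau(0),\tau(1),\ldots$ as in Lemma \ref{bounded}, lying in distinct $\SL_n(K)$-orbits. Let $k^*$ be the ultrapower of $k$ with respect to a nonprincipal ultrafilter on ${\mathbb N}$.

The field $k^*$ is of type (F). Indeed, for each $d$ there is an irreducible $P_d\in k[X]$ such that every polynomial of degree $d$ over $k$ splits in $k[X]/(P_d)$. This is a first order statement, so it also holds over $k^*$.

For each real $r>0$ consider the sequence $\big(\tau(\lfloor ri\rfloor)\big)_{i\in{\mathbb N}}$. The degrees are bounded, so passing to the ultrapower coefficient by coefficient gives a point $\tau^r\in Y(R\otimes_kk^*)$. Suppose that $g\tau^r=\tau^s$ with $g\in\SL_n(k^*(t))$. The entries of $g$ involve finitely many elements of $k^*$. By \L o\'s's theorem, $\tau(\lfloor ri\rfloor)$ and $\tau(\lfloor si\rfloor)$ are then in the same $\SL_n(K)$-orbit for infinitely many $i$. This forces $r=s$.

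Hence $\Xi(C_{k^*},G)$ is uncountable. This contradicts Proposition \ref{countable} for the base field $k^*$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

After shrinking $C$, the quotient $G/G^0$ is finite \'etale, and $H^1(C,G/G^0)$ is finite by (F2). The torsors with the same image in this set as a given $E$ come, after twisting, from $H^1(C,({}^EG)^0)$. So we may assume that $G$ has connected fibers. Shrinking again, $C$ is finite \'etale over an open subset of ${\mathbb A}^1$. By Weil restriction and Shapiro's lemma we may assume that $C\subset{\mathbb A}^1$.

We now use induction on $\dim G$. Let $N$ be the unipotent radical of $G_K$ or a central split torus. The inner twists of $N$ have trivial $H^1$, so $H^1(K,G)\to H^1(K,G/N)$ is injective. By induction we may assume that $G$ is reductive and that $G_K$ has no nontrivial central split torus.

If ${}^EG_K$ is isotropic, it then has a proper parabolic subgroup. This subgroup extends over $C$, because the scheme of parabolic subgroups is projective. There are finitely many types of parabolic subgroups. For each type that occurs, fix a torsor $E_0$ and a parabolic subgroup $P\subset{}^{E_0}G$ of that type. After twisting by $E_0$, every torsor whose twisted group has a parabolic subgroup of this type reduces to $P$. By induction $\Xi(C,P)$ is finite. The remaining torsors are covered by Proposition \ref{aniso}. \hfill$\square$

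\subsection{Proof of Theorem \ref{good}}

Let $G_0$ be the split form of $G$. By (F3), a form with good reduction everywhere comes from an $\Aut\,G_0$-torsor over $C$. By (F2), these torsors have finitely many images under the map to the group of components. So we may consider only the twists of a fixed semisimple $C$-group by torsors under its adjoint group, and we may also fix the Tits index over $K$.

Choose one such twist, and extend a minimal parabolic $K$-subgroup of its adjoint group to a parabolic subgroup $P$ over $C$. As above, all the other twists come from $\Xi(C,P)$. The hypothesis on the anisotropic kernel says that $P_K$ is quasi-classical, so Theorem \ref{main} applies. \hfill$\square$

\subsection{Proof of Theorem \ref{proper}}

By twisting, it suffices to consider the kernel. Shrink $C$ so that $G$ extends to a $C$-group. By (F3), a class that is trivial over every $K_x$ lies in $\Xi(C,G)$, which is finite. \hfill$\square$

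\subsection{Proof of Theorem \ref{super}}

By the table in \S4 of \cite{GP}, the simple factors of $(\Aut\,\fg)^0$ over $\bar k$ have type $A,B,C,D$ or $G_2$. Type $D_4$ occurs only for $\mathfrak{osp}(8|2n)$ and $H(8)$, and then only once. These two superalgebras have split models whose automorphism groups have two components. On any of their forms, the Galois group therefore acts on the $D_4$ diagram through a group of order at most $2$. So $\Aut\,\fg$ is quasi-classical over $K$. By Theorem \ref{main}, the twisted current algebras fall into finitely many classes over $K$.

It remains to see that two algebras which are isomorphic over $K$ are in the same genus. Over a local ring of $C$, their isomorphisms form a generically trivial torsor under a twist of $\Aut\,\fg$. The generic point extends to a section of the associated finite \'etale torsor. This reduces us to a generically trivial torsor under the identity component. Modulo the unipotent radical that torsor is trivial by (F4). The unipotent radical is a successive extension of vector groups, so the torsor itself is trivial. \hfill$\square$

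\medskip\noindent
{\bf Remark.} In the proof of Theorem \ref{main}, the restriction on the type is needed only for Proposition \ref{adjoint}. So if the good reduction conjecture holds for the remaining exceptional types, over all fields of type (F) and characteristic zero, then Theorems \ref{main} and \ref{proper} hold for all linear algebraic groups. It would even suffice to show that the forms with good reduction are countable in number.

\end{document}
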